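\documentclass[11pt, a4paper]{amsart}
\title{Kobayashi's conjecture reduces to Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath, amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
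\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
We show that a Kobayashi hyperbolic projective manifold has ample canonical bundle unless it contains an immersed simply connected manifold with trivial canonical bundle and Picard number one. The proof constructs curves of small genus from real nef classes, and needs neither abundance nor the cone conjecture. We also show that no Calabi--Yau $n$-fold of Picard number $\rho>n/3$ is hyperbolic. This covers all Calabi--Yau manifolds with $\rho\geq 2$ up to dimension five.
\end{abstract}
\maketitle

\section{Introduction}
A complex projective manifold $X$ is Kobayashi hyperbolic precisely when every holomorphic map $\CC \rightarrow X$ is constant. This puts a strong constraint on the algebraic curves in $X$. Demailly~\cite{Demailly} showed that for an ample divisor $H$ there is a constant $\delta>0$ such that
\begin{equation}\label{eq:hyp}
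2g(C)-2 \geq \delta\, (H\cdot C)
\end{equation}
for every integral curve $C \subset X$, where $g(C)$ is the geometric genus. A manifold satisfying \eqref{eq:hyp} is called algebraically hyperbolic. A curve is hyperbolic exactly when its canonical bundle is ample, and one implication is expected to persist in every dimension:

\begin{conjecture}[Kobayashi~\cite{Kobayashi}]
A Kobayashi hyperbolic projective manifold has ample canonical bundle. In particular, a projective manifold of positive dimension with $K_X \equiv 0$ is not hyperbolic.
\end{conjecture}

For surfaces, the conjecture follows from classification and the existence of rational curves on K3 surfaces~\cite{MoriMukai}. Peternell~\cite{Peternell} reduced the three-dimensional case to Calabi--Yau threefolds, and these contain rational curves once the Picard number $\rho$ exceeds $13$~\cite{HBW}. Hyperk\"ahler manifolds have been treated using ergodicity and the Torelli theorem~\cite{Verbitsky, KV}.

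In general, one has to understand classes on the boundary of the nef cone. For rational classes this is the abundance problem. Proofs of abundance, and of numerical semiampleness for nef adjoint classes, have recently been announced in~\cite{OAIa, OAIb}. These results say nothing about irrational boundary classes. The usual way to handle those is the Morrison--Kawamata cone conjecture: if the nef cone is not rational polyhedral, it predicts an infinite automorphism group, which a hyperbolic manifold cannot have. In this way Diverio and Ferretti~\cite{DF} observed that the cone conjecture would reduce the three-dimensional problem to Picard number one. There has been recent progress on the cone conjecture for rationally connected pairs~\cite{Xu}, but it is not known for Calabi--Yau manifolds in general.

We obtain the reduction to Picard number one unconditionally and in every dimension.

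\begin{theorem}\label{thm:main}
Let $X$ be an algebraically hyperbolic projective manifold of dimension $n\geq 1$.
\begin{enumerate}
\item If $K_X$ is not ample, then there is a finite unramified morphism $Z \rightarrow X$, where $Z$ is a simply connected projective manifold with $K_Z \sim 0$, $\rho(Z)=1$ and $\dim Z \geq 3$.
\item If $K_X \equiv 0$, then $\Nef(X)$ is rational polyhedral and $\rho(X) \leq n/3$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
\hfill
\begin{enumerate}
\item Kobayashi's conjecture holds in dimension at most $n$ if and only if it holds for simply connected manifolds of dimension at most $n$ with trivial canonical bundle and Picard number one.
\item A projective $n$-fold with $K_X \equiv 0$ and $\rho(X)>n/3$ contains a nonconstant entire curve. This applies to all Calabi--Yau manifolds of dimension at most five with $\rho \geq 2$.
\end{enumerate}
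\end{corollary}

\subsection*{Outline of proof}
Suppose that $L$ is very ample and $L-K_X$ is pseudo-effective. A complete intersection of $n-1$ members of $|L|$ has degree $H\cdot L^{n-1}$ and genus at most a constant times $L^n$. The ratio of genus to degree would therefore tend to zero if $L$ approached the locus of classes of volume zero. The difficulty is that there need not be any integral classes close to that locus.

Our main technical result (see Section~\ref{sec:curves}) is that integrality can be dropped. It is enough to bound the Seshadri constant $\varepsilon(L)$ at a very general point.

\begin{definition}
A collection of integral curves \emph{sweeps out} $X$ if no countable union of proper closed subsets of $X$ contains all of them.
\end{definition}

\begin{theorem}\label{thm:curves}
For each $n \geq 2$ there is a constant $c_n\geq 1$ with the following property. Let $X$ be a projective manifold of dimension $n$ with an ample divisor $H$. Let $L$ be an ample $\QQ$-divisor such that $\varepsilon(L) \geq 1$ and $L-K_X$ is pseudo-effective. Then $X$ is swept out by curves $C$ with
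\[
\frac{g(C)}{H\cdot C} \leq c_n\, \frac{L^n}{H\cdot L^{n-1}}.
\]
\end{theorem}

The point is that $c_n$ does not depend on the denominators of $L$. To achieve this, we blow up about $L^n$ very general points. From an integral multiple of $L$ we then subtract almost as much of the exceptional divisor as pseudo-effectivity allows. The resulting integral class lies close to the boundary of the pseudo-effective cone, and the curves are cut out by one of its adjoint linear systems.

In Section~\ref{sec:kobayashi}, we combine Theorem~\ref{thm:curves} with the work of Ein, K\"uchle and Lazarsfeld~\cite{EKL} to obtain a dichotomy which treats rational and irrational classes alike.

\begin{theorem}\label{thm:dichotomy}
Let $X$ be a projective manifold of dimension $n \geq 2$ with a very ample divisor $H$. Let $\xi \in N^1(X)_\RR$ be nef but not big, and suppose that $\xi-K_X$ is pseudo-effective. For every $0<\eta \leq 1$, at least one of the following holds:
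\begin{enumerate}
\item $X$ is swept out by curves with $g(C) \leq \eta\,(H\cdot C)$.
\item $X$ is swept out by curves with $\xi\cdot C=0$ and $H\cdot C \leq (2n^2c_n/\eta)^n$.
\end{enumerate}
\end{theorem}

On an algebraically hyperbolic manifold, the first alternative fails for small $\eta$, and Theorem~\ref{thm:main} follows by studying nef reductions. In Section~\ref{sec:examples}, we show that a Calabi--Yau manifold whose pseudo-effective cone is not rational polyhedral is swept out by curves whose genus grows sublinearly in the degree, with an explicit exponent.

We do not prove Kobayashi's conjecture in full. Our argument does not reach Picard number one. For $n\geq 6$ and $2 \leq \rho \leq n/3$, it also leaves open manifolds with $K_X\equiv 0$ that are fibered in lower-dimensional counterexamples, should any exist.

\section{Preliminaries}
We work over $\CC$, and a projective manifold is smooth and connected. For real divisor classes we write $D \preceq D'$ if $D'-D$ is pseudo-effective. In this case $\vol(D) \leq \vol(D')$. Divisors are integral unless stated otherwise.

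Let $A$ be a nef and big $\QQ$-divisor on a projective manifold $Y$ of dimension $n \geq 2$, and let $x_1, \dots, x_r$ be distinct points. Their Seshadri constant is
\[
\varepsilon(A; x_1, \dots, x_r)=\inf_C \frac{A\cdot C}{\sum_i \mult_{x_i}C},
\]
where $C$ runs over the integral curves through at least one of the points. If $\pi$ is the blowup of the points and $E$ is the sum of the exceptional divisors, this is the largest $s$ for which $\pi^*A-sE$ is nef. We write $\varepsilon(A)$ for the value at one very general point. It is unchanged by birational pullback and does not decrease when a nef class is added. It satisfies $\varepsilon(A)^n \leq A^n$.

Besides the Kawamata--Viehweg and Nadel vanishing theorems, we use the following results.

\begin{theorem}\label{thm:standard}
Let $Y$ be a projective manifold of dimension $n\geq 2$.
\begin{enumerate}
\item \textup{(Fujita, \cite[Theorem 11.4.4]{Lazarsfeld})} If $N$ is big, there are a birational morphism $\mu \colon Y_1 \rightarrow Y$ from a projective manifold and an ample $\QQ$-divisor $P \preceq \mu^*N$ with $P^n \geq \vol(N)/2$.
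\item \textup{(Siu, \cite[Theorem 2.2.15]{Lazarsfeld})} If $M$ and $D$ are nef real classes with $M^n>n\,D\cdot M^{n-1}$, then $M-D$ is big.
\item \textup{(\cite[Theorem 3.1]{EKL})} Let $A$ be a nef and big $\QQ$-divisor, and let $\cB$ be a countable union of proper closed subsets. If $A^d\cdot V \geq d^d$ for every subvariety $V \not\subset \cB$ of dimension $1 \leq d\leq n$, then $\varepsilon(A) \geq 1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Nef reduction, {\cite[Theorem 2.1]{Reduction}}]\label{thm:reduction}
Let $D$ be a nef divisor on a projective manifold $X$. There is an almost holomorphic dominant rational map from $X$, with connected fibers, whose fiber $F$ through a very general point $x$ satisfies:
\begin{itemize}
\item $D|_F \equiv 0$;
\item every integral curve $C$ through $x$ with $D\cdot C=0$ is contained in $F$.
\end{itemize}
\end{theorem}

Since the map is almost holomorphic, $F$ is a projective manifold with trivial normal bundle, so $K_F=K_X|_F$. If $X$ is swept out by curves with $D\cdot C=0$, then $\dim F>0$.

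We also collect some well-known consequences of hyperbolicity.

\begin{lemma}\label{lem:hyp}
Let $X$ be an algebraically hyperbolic projective manifold of positive dimension.
\begin{enumerate}
\item A projective manifold with a finite morphism to $X$ is algebraically hyperbolic.
\item $K_X$ is nef, and it is ample if it is big.
\item If $K_X \equiv 0$, then $\Nef(X)=\Eff(X)$, the manifold $X$ is not an abelian variety, and $\dim X \geq 3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the Riemann--Hurwitz formula.

Since $X$ has no rational curves, the cone theorem shows that $K_X+t\Delta$ is nef for every effective $\QQ$-divisor $\Delta$ and all small $t \geq 0$. If $K_X$ is big, write $K_X \equiv A+\Delta$ with $A$ ample. Then $(1+t)K_X \equiv (K_X+t\Delta)+tA$ is ample, which proves (2).

If $K_X \equiv 0$, the same observation shows that every effective divisor is nef. Abelian varieties are not algebraically hyperbolic~\cite[Theorem 2.1]{Demailly}, and projective K3 surfaces contain rational curves~\cite{MoriMukai}. A curve or surface with $K\equiv 0$ has a finite \'etale cover of one of these two types, so (3) follows from (1).
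\end{proof}

\section{Curves of small genus}\label{sec:curves}
In this section, all manifolds have dimension $n \geq 2$.

\subsection{Adjoint systems with many sections}
The first lemma is a form of a theorem of K\"uchle~\cite{Kuchle}. We include the short argument.

\begin{lemma}\label{lem:kuchle}
Let $A$ be a nef and big $\QQ$-divisor on a projective manifold with $\varepsilon(A) \geq 1$. If $1 \leq r \leq A^n$, then $\varepsilon(A; x_1, \dots, x_r) \geq 1/2$ for very general points $x_1, \dots, x_r$.
\end{lemma}
\begin{proof}
Since $A^n>r-1$, we may fix a sufficiently divisible $k$ with
\[
h^0(kA)>(r-1)\binom{k+n-1}{n}.
\]
For any set of at most $r-1$ points, the members of $|kA|$ with multiplicity at least $k$ at these points then form a nonempty linear system. As the tuple $(x_1,\dots,x_r)$ is general, the base locus of the system attached to a proper subset of the $x_i$ contains none of the remaining points.

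Let $C$ be an integral curve through exactly $j\geq 1$ of the points. After renumbering, these are $x_1, \dots, x_j$, with multiplicities $m_1 \geq \dots \geq m_j>0$. If $j=1$, then $A\cdot C \geq m_1$ because $\varepsilon(A) \geq 1$. If $j \geq 2$, choose a member of $|kA|$ which has multiplicity at least $k$ at $x_1, \dots, x_{j-1}$ and misses $x_j$. It does not contain $C$, so
\[
A\cdot C \geq m_1+\dots+m_{j-1} \geq \tfrac12(m_1+\dots+m_j). \qedhere
\]
\end{proof}

We will use the following inequality twice. Suppose that $|G|$ defines a generically finite rational map, and let $M$ be its free part on a resolution. The image is a nondegenerate $n$-fold in $\PP^{h^0(G)-1}$, so it has degree at least $h^0(G)-n$. Hence
\begin{equation}\label{eq:degree}
h^0(G)-n \leq M^n \leq \vol(G).
\end{equation}

\begin{proposition}\label{prop:adjoint}
There are positive constants $a$ and $b$, depending only on $n$, with the following property. Let $N$ be a divisor on a projective manifold $Y$, and suppose that
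\begin{itemize}
\item $K_Y \preceq N$;
\item there are a birational morphism $\mu \colon Y_1 \rightarrow Y$ from a projective manifold and a nef and big $\QQ$-divisor $A \preceq \mu^*N$ with $\varepsilon(A) \geq 1$.
\end{itemize}
Then there are a birational morphism $\nu \colon Y' \rightarrow Y$ from a projective manifold and a big base-point-free divisor $M \preceq a\,\nu^*N$, such that the intersection $C$ of $n-1$ general members of $|M|$ is a smooth connected curve with
\[
g(C) \leq b\, M^n.
\]
\end{proposition}
\begin{proof}
Set $v=\vol(N)$, so that $v \geq A^n \geq 1$. Let $m=4n+7$ and $F=K_Y+mN$. We first show that $|F|$ is generically finite, and that its number of sections is at least proportional to $v$.

By Theorem~\ref{thm:standard}(1), after replacing $Y_1$ by a higher model there is an ample $\QQ$-divisor $P \preceq \mu^*N$ with $P^n \geq v/2$. The ample $\QQ$-divisor $B=A+P$ satisfies
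\[
B \preceq 2\mu^*N, \qquad \varepsilon(B) \geq 1, \qquad B^n \geq 1+v/2.
\]
In particular $r=\lfloor B^n \rfloor \geq v/2$. The class
\[
m\,\mu^*N-(2n+3)B=(2n+3)(2\mu^*N-B)+\mu^*N
\]
is big, so it is represented by an effective $\QQ$-divisor $\Delta$.

Choose very general points $x_1, \dots, x_r \in Y_1$ outside the support of $\Delta$. Let $\pi$ be their blowup, with total exceptional divisor $E$, and fix a rational number $\beta$ with $2n+2<\beta<2n+3$. By Lemma~\ref{lem:kuchle}, the class $\beta\,\pi^*B-(n+1)E$ is ample. Represent it by a $\QQ$-divisor with coefficients less than one whose support is smooth and transverse to $E$, and let $D \equiv \beta B$ be its pushforward. Near $x_i$, the multiplier ideal of $D+\Delta$ is
\[
\cJ(D+\Delta)=\pi_*\cO\big((n-1)E-(n+1)E\big)=\mathfrak{m}_{x_i}^2.
\]
The class $m\,\mu^*N-D-\Delta \equiv (2n+3-\beta)B$ is ample. Nadel vanishing therefore shows that
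\[
H^0(Y, F)=H^0(Y_1, K_{Y_1}+m\,\mu^*N) \longrightarrow \bigoplus_{i=1}^r \cO_{x_i}/\mathfrak{m}_{x_i}^2
\]
is surjective. Thus $|F|$ is generically finite and $h^0(F) \geq (n+1)r$. Let $\nu \colon Y' \rightarrow Y$ resolve $|F|$, and let $M$ be the free part. By \eqref{eq:degree},
\begin{equation}\label{eq:lower}
M^n \geq (n+1)r-n \geq r \geq v/2.
\end{equation}
Set $G=K_Y+(n+1)F$ and $a=n+2+(n+1)m$. Since $K_Y \preceq N$, we have $G \preceq aN$ and $M \preceq \nu^*F \preceq a\,\nu^*N$.

It remains to bound the genus, and we may assume $g(C) \geq 1$. Let $V_j$ be the intersection of $j$ general members of $|M|$, so that $V_0=Y'$ and $V_{n-1}=C$. These varieties are smooth and connected by Bertini's theorem, and $M$ is nef and big on each of them. For $j \leq n-2$, Kawamata--Viehweg vanishing gives $H^1(V_j, K_{V_j}+(n-j-1)M)=0$, so the restriction
\[
H^0\big(V_j, K_{V_j}+(n-j)M\big) \longrightarrow H^0\big(V_{j+1}, K_{V_{j+1}}+(n-j-1)M\big)
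\]
is surjective. It follows that
\[
g(C) \leq g(C)-1+M^n=h^0(C, K_C+M) \leq h^0(Y', K_{Y'}+nM) \leq h^0(Y, K_Y+nF).
\]
In particular $K_Y+nF$ is effective, so $|G|$ is generically finite. Using \eqref{eq:degree}, \eqref{eq:lower} and $v \geq 1$, we obtain
\[
g(C) \leq h^0(G) \leq a^nv+n \leq 2(a^n+n)\,M^n.
\]
We may therefore take $b=2(a^n+n)$.
\end{proof}

These curves have large degree whenever $N$ is close to the boundary of the pseudo-effective cone:

\begin{corollary}\label{cor:boundary}
In the situation of Proposition~\ref{prop:adjoint}, let $H$ be a nef divisor on $Y$. Suppose that $N-\theta H$ is not pseudo-effective for some $\theta>0$. Then
\[
g(C) \leq nab\,\theta\,(\nu^*H\cdot C).
\]
\end{corollary}
\begin{proof}
Since $M-a\theta\,\nu^*H \preceq a\,\nu^*(N-\theta H)$, the class $M-a\theta\,\nu^*H$ is not big. Theorem~\ref{thm:standard}(2) gives $M^n \leq na\theta\,(\nu^*H\cdot M^{n-1})$, and $C$ has class $M^{n-1}$.
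\end{proof}

A general $C$ maps birationally onto its image in any birational model of $Y'$, and these images sweep out that model.

\subsection{Proof of Theorem~\ref{thm:curves}}
\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Since $\varepsilon(L) \geq 1$, we have $L^n \geq 1$. Set $r=\lfloor L^n \rfloor$, so that $r \leq L^n<2r$. Let $Y \rightarrow X$ be the blowup of $r$ very general points, with total exceptional divisor $E$. We omit pullbacks to $Y$ from the notation. For $s \geq 0$, define
\[
T(s)=\max\{t \in \RR \mid L+sH-tE \text{ is pseudo-effective}\},
\]
and write $T=T(0)$.

We first show that this function increases quickly. By Lemma~\ref{lem:kuchle}, the class $L-\frac12E$ is nef. Hence
\[
0 \leq (L-TE)\cdot\left(L-\tfrac12E\right)^{n-1}=L^n-\frac{rT}{2^{n-1}},
\]
which gives $T \leq 2^n$. On the other hand, counting sections as in Lemma~\ref{lem:kuchle} shows that $T(s) \geq ((L+sH)^n/r)^{1/n}$ for rational $s\geq 0$. Let
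\[
u=(2^n+1)^n\,\frac{L^n}{H\cdot L^{n-1}}.
\]
Then $(L+uH)^n \geq u\,(H\cdot L^{n-1}) \geq (2^n+1)^nr$, and therefore
\[
T(u) \geq 2^n+1 \geq T+1.
\]
By convexity, this controls what happens when $H$ is subtracted. Suppose that $L-sH-tE$ is pseudo-effective for some $s>0$ and $t \in \RR$. Adding $u$ times this class to $s$ times $L+uH-T(u)E$, we find that $ut+sT(u) \leq (u+s)T$. Thus
\begin{equation}\label{eq:slope}
L-sH-tE \text{ pseudo-effective} \quad \Longrightarrow \quad t \leq T-\frac{s}{u}.
\end{equation}

We now construct an integral divisor close to the boundary. Choose an integer $k \geq 1$ such that $kL$ is integral, and a real number $e \in [n-1, n)$ such that $(k-1)T-e$ is an integer. Set
\[
N=kL-\big((k-1)T-e\big)E=(k-1)(L-TE)+L+eE.
\]
The first expression shows that $N$ is integral. The second shows that
\[
L \preceq N \qquad \text{and} \qquad K_Y=K_X+(n-1)E \preceq L+eE \preceq N.
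\]
So Proposition~\ref{prop:adjoint} applies with $A=L$.

Suppose that $N-\theta H$ is pseudo-effective for some $\theta>0$. Dividing by $k$ and applying \eqref{eq:slope} gives
\[
(k-1)T-e \leq kT-\frac{\theta}{u}.
\]
The integer $k$ cancels, and we are left with $\theta \leq (T+e)u<(2^n+n)u$. Corollary~\ref{cor:boundary} therefore applies with $\theta=(2^n+n)u$. The images in $X$ of the resulting curves satisfy the required inequality with
\[
c_n=nab\,(2^n+n)(2^n+1)^n. \qedhere
\]
\end{proof}

\begin{remark}
The degree of the curves may grow with $k$, and their geometric genus is kept small by their singularities. Curves of a similar kind, with a point of high multiplicity determined by a Pell equation, are used by Bauer~\cite{Bauer} to compute Seshadri constants of abelian surfaces.
\end{remark}

\section{Kobayashi's conjecture}\label{sec:kobayashi}
\subsection{Nef classes of volume zero}
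\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Set $R=2nc_n/\eta \geq 1$, and suppose that (2) fails. Then there is a countable union $\cB$ of proper closed subsets containing every integral curve with $\xi\cdot C=0$ and $H\cdot C \leq (nR)^n$. Curves of bounded degree represent only finitely many numerical classes. So there is $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
\xi\cdot C \geq \kappa \quad \text{for every integral curve } C \not\subset \cB \text{ with } H\cdot C \leq (nR)^n.
\end{equation}
Fix $\lambda \geq 1$ with $\lambda\kappa \geq n^nR^{n-1}$, and consider the ample real class
\[
L_0=\lambda\xi+\frac{1}{R}H.
\]

We claim that $L_0^d\cdot V \geq d^d$ for every subvariety $V \not\subset \cB$ of dimension $d \geq 1$. If $H^d\cdot V>(nR)^n$, this holds because $L_0^d\cdot V \geq R^{-d}H^d\cdot V$. Otherwise, cut $V$ with $d-1$ very general members of $|H|$. This gives an integral curve $C \not\subset \cB$ of degree at most $(nR)^n$, and \eqref{eq:kappa} shows that
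\[
L_0^d\cdot V \geq \lambda R^{1-d}\,(\xi\cdot C) \geq n^n.
\]
This proves the claim.

Since $\xi$ is nef and not big, we have $\xi^n=0$, so that
\[
L_0^n=L_0^n-(\lambda\xi)^n=\frac1R\sum_{i=0}^{n-1}H\cdot L_0^i\cdot(\lambda\xi)^{n-1-i} \leq \frac nR\, H\cdot L_0^{n-1}.
\]
Choose a $\QQ$-divisor $L$ such that $L-L_0$ is ample and so small that $L^n \leq \frac{2n}{R}H\cdot L^{n-1}$. The claim holds for $L$ as well, so $\varepsilon(L) \geq 1$ by Theorem~\ref{thm:standard}(3). Moreover $K_X \preceq \xi \preceq L$. By Theorem~\ref{thm:curves}, $X$ is swept out by curves with $g(C)/(H\cdot C) \leq 2nc_n/R=\eta$.
\end{proof}

\begin{corollary}\label{cor:trivialcurves}
Let $X$ be an algebraically hyperbolic projective manifold of dimension at least two, with a very ample divisor $H$. There is a constant $d_0$ with the following property. For every real class $\xi$ which is nef, not big and satisfies $K_X \preceq \xi$, the manifold $X$ is swept out by curves with $\xi\cdot C=0$ and $H\cdot C \leq d_0$.
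\end{corollary}
\begin{proof}
Let $\delta$ be as in \eqref{eq:hyp}. The first alternative in Theorem~\ref{thm:dichotomy} is impossible for $\eta=\min(1, \delta/2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (2), so suppose that $K_X \equiv 0$. By Lemma~\ref{lem:hyp}(3), we have $n \geq 3$, and no class on the boundary of $\Nef(X)$ is big.

Let $\gamma_1, \dots, \gamma_l$ be the numerical classes of the integral curves of degree at most $d_0$. By Corollary~\ref{cor:trivialcurves}, the boundary of $\Nef(X)$ is contained in $\bigcup_i \gamma_i^\perp$. The open convex cone on which all the $\gamma_i$ are positive thus contains the ample cone and misses its boundary. It is therefore equal to the ample cone, and $\Nef(X)$ is rational polyhedral.

Fix a very general point $x \in X$. For each proper face $\Phi$ of $\Nef(X)$, including $\{0\}$, choose a divisor in the relative interior of $\Phi$. Let $G_\Phi$ be the fiber through $x$ of its nef reduction. By Theorem~\ref{thm:reduction}:
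\begin{itemize}
\item every curve in $G_\Phi$ is orthogonal to $\Phi$;
\item every integral curve through $x$ which is orthogonal to $\Phi$ lies in $G_\Phi$.
\end{itemize}
Since $G_\Phi$ is covered by curves through $x$, it follows that $G_\Phi \subset G_{\Phi'}$ whenever $\Phi' \subset \Phi$. By Corollary~\ref{cor:trivialcurves}, $G_\Phi$ has positive dimension. It is algebraically hyperbolic with numerically trivial canonical bundle, so Lemma~\ref{lem:hyp} gives
\begin{equation}\label{eq:three}
\dim G_\Phi \geq 3.
\end{equation}

Now choose a flag of faces $\Phi_1 \supset \dots \supset \Phi_\rho=\{0\}$, where $\rho=\rho(X)$ and $\Phi_j$ has codimension $j$. For $1 \leq j<\rho$, there is a facet $\Psi$ which contains $\Phi_{j+1}$ but not $\Phi_j$. The faces $\Psi$ and $\Phi_j$ together span $N^1(X)_\RR$, so $G_\Psi \cap G_{\Phi_j}$ contains no curve. Thus $G_\Psi$ and $G_{\Phi_j}$ are subvarieties of the manifold $G_{\Phi_{j+1}}$ with finite nonempty intersection. By \eqref{eq:three},
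\[
\dim G_{\Phi_{j+1}} \geq \dim G_{\Phi_j}+\dim G_\Psi \geq \dim G_{\Phi_j}+3.
\]
By induction, $n=\dim G_{\Phi_\rho} \geq 3\rho$. This proves (2).

We now prove (1). Since $K_X$ is not ample, we have $n \geq 2$, and Lemma~\ref{lem:hyp}(2) shows that $K_X$ is nef and not big. Apply Corollary~\ref{cor:trivialcurves} to $\xi=K_X$. It shows that a very general fiber of the nef reduction of $K_X$ is a submanifold of positive dimension with numerically trivial canonical bundle.

Consider the projective manifolds $Z$ of positive dimension which have $K_Z \equiv 0$ and admit a finite unramified morphism to $X$. We have just seen that one exists, and we choose one of minimal dimension. By the Beauville--Bogomolov theorem~\cite{Beauville}, a finite \'etale cover of $Z$ is a product of an abelian variety and of simply connected manifolds with trivial canonical bundle. By Lemma~\ref{lem:hyp}, the abelian factor is a point. Replacing $Z$ by this cover, we may assume that $Z$ is simply connected with $K_Z \sim 0$. The same lemma gives $\dim Z \geq 3$.

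Suppose that $\rho(Z) \geq 2$. By (2), $\Nef(Z)$ has a nonzero proper rational face $\Phi$. The submanifold $G_\Phi \subset Z$ constructed above has positive dimension and numerically trivial canonical bundle. It is different from $Z$ because $\Phi \neq \{0\}$. This contradicts the minimality of $\dim Z$, so $\rho(Z)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Kobayashi hyperbolic manifolds are algebraically hyperbolic, and a compact manifold is Kobayashi hyperbolic exactly when it has no nonconstant entire curve~\cite{Demailly}. The latter property passes from $X$ to $Z$ along a finite morphism $Z \rightarrow X$. Both statements now follow from Theorem~\ref{thm:main}.
\end{proof}

\section{Examples and applications}\label{sec:examples}
\subsection{Calabi--Yau manifolds with non-polyhedral cones}
A single rational curve destroys hyperbolicity, but says little about the curves through a general point. We now produce curves of small genus through a general point whenever the pseudo-effective cone is not rational polyhedral, whether or not $X$ contains rational curves. We need two further results.

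\begin{theorem}\label{thm:extra}
\hfill
\begin{enumerate}
\item \textup{(Looijenga, \cite[Proposition-Definition 4.1]{Looijenga}, for the trivial group.)} Let $\Lambda$ be a lattice, and let $\mathcal{C} \subset \Lambda_\RR$ be an open convex cone containing no line. If the convex hull of $\mathcal{C} \cap \Lambda$ has finitely many extreme points, then $\overline{\mathcal{C}}$ is rational polyhedral.
\item \textup{(Birkar, \cite{Birkar}.)} There is an integer $m_0$, depending only on $n$, with the following property. Let $X'$ be a projective $n$-fold with canonical singularities, and let $A'$ be a nef and big integral Weil divisor with $A'-K_{X'}$ pseudo-effective. Then $|m_0A'|$ defines a birational map.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sublinear}
Let $X$ be a projective manifold of dimension $n$ and Picard number $\rho$ with $K_X \equiv 0$, and let $H$ be ample. Suppose that $\Eff(X)$ is not rational polyhedral. Then there is a constant $c$ such that, for infinitely many $d$, the manifold $X$ is swept out by curves with
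\[
H\cdot C=d \qquad \text{and} \qquad g(C) \leq c\, d^{\,1-\frac{1}{(n-1)(\rho-1)}}.
\]
\end{theorem}
\begin{proof}
The hypothesis forces $n \geq 2$ and $\rho \geq 2$. Fix a Euclidean norm on $N^1(X)_\RR$. We write $\lesssim$ for an inequality up to a constant depending only on $X$, $H$ and this norm.

By Theorem~\ref{thm:extra}(1), the convex hull of the big integral classes has extreme points $A$ of arbitrarily large norm. For such an $A$, let $\tau>0$ be maximal with $\tau H \preceq A$. The set
\[
S=\{y \in N^1(X)_\RR \mid A+y \text{ and } A-y \text{ are big}\}
\]
is open, convex and symmetric. Since $A$ is extreme, $S$ contains no nonzero integral class, so its volume is bounded by Minkowski's theorem. On the other hand, $S$ contains $A/2$. It also contains $\tau U$, where $U$ is the fixed neighbourhood of $0$ on which $H \pm y$ are big. Hence
\begin{equation}\label{eq:minkowski}
\|A\|\,\tau^{\rho-1} \lesssim 1.
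\end{equation}

By \cite{BCHM}, $A$ has a minimal model $X \dashrightarrow X'$. Since $K_X \equiv 0$, the variety $X'$ has canonical singularities and $K_{X'} \equiv 0$. Multiples of $A$ have the same sections as multiples of its transform, so $|m_0A|$ is birational by Theorem~\ref{thm:extra}(2). Its free part on a resolution is big and base-point-free, and so has Seshadri constant at least one at a general point.

We may thus apply Proposition~\ref{prop:adjoint} and Corollary~\ref{cor:boundary} with $N=m_0A$ and $\theta=2m_0\tau$. The resulting curves sweep out $X$, have degree $d=\nu^*H\cdot M^{n-1}$, and satisfy $g(C) \lesssim \tau d$. The nef divisor $M$ satisfies $M \preceq t\,\nu^*H$ for some $t \lesssim \|A\|$, so $d \lesssim \|A\|^{n-1}$. Together with \eqref{eq:minkowski}, this gives
\[
g(C) \lesssim \|A\|^{-\frac{1}{\rho-1}}\,d \lesssim d^{\,1-\frac{1}{(n-1)(\rho-1)}}.
\]
Finally, $g(C) \geq 1$ because $X$ is not uniruled. The first inequality then shows that $d \rightarrow \infty$ as $\|A\| \rightarrow \infty$.
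\end{proof}

\subsection{Further consequences and limits of the method}
\begin{example}
Let $X$ be a Calabi--Yau manifold of any dimension with $\rho(X) \geq 2$. Suppose that $X$ has no almost holomorphic fibration whose base and fibers both have positive dimension. Then $X$ is not algebraically hyperbolic. Otherwise, the nef reduction of a nonzero proper face of $\Nef(X)$, as constructed in the proof of Theorem~\ref{thm:main}, would be such a fibration.
\end{example}

\begin{example}
Let $X$ be a projective manifold whose universal cover contains no compact subvariety of positive dimension. A morphism from a simply connected projective manifold to $X$ lifts to the universal cover, so it is constant. By Theorem~\ref{thm:main}(1), $X$ satisfies Kobayashi's conjecture.
\end{example}

\begin{example}
Let $X$ be the double cover of $\PP^3 \times \PP^3$ branched along a smooth divisor of bidegree $(8,8)$. This is a Calabi--Yau sixfold with $\rho(X)=2$. The two boundary rays of $\Nef(X)$ are rational, and define fibrations in Calabi--Yau threefolds of Picard number one. Both conclusions of Theorem~\ref{thm:main}(2) hold for $X$, with equality in the second. Our method therefore does not detect entire curves on $X$, and extending it to all Calabi--Yau sixfolds with $\rho=2$ would require a further idea.
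\end{example}

\end{document}
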